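# Large deviations for ranks of random local projections and the quantum $k$-SAT threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $m$ independent, unitarily invariant random projections of rank $r$, each acting on $k$ randomly chosen qubits out of $n$. For $r=1$, asking whether they annihilate a common nonzero vector is the random quantum $k$-SAT problem. We determine the order of its threshold: for large $k$, the critical value of $m/n$ lies between $(1/\mathrm e-o(1))\,2^k/(rk^2)$ and $(\pi^2/4+o(1))\,2^k/(rk^2)$. The upper bound comes from a large deviation estimate for the position of the solution space relative to a fixed flag.

## Introduction

Quantum $k$-SAT was introduced by Bravyi [B], and its random version by Laumann, Moessner, Scardicchio and Sondhi [LMSS]. A *random clause* is an independent pair $(T,P)$. Here $T$ is a uniformly distributed ordered $k$-tuple of distinct points of $[n]=\{1,\dots,n\}$, and $P$ is a unitarily invariant random projection of rank $r$ in $M_{2^k}(\mathbb C)$. The clause acts on $\mathcal H=(\mathbb C^2)^{\otimes n}$ by the projection $P_T$, which is $P$ on the qubits of $T$ and the identity on the others. Let $G_m$ be the projection onto the common kernel of $m$ independent clauses. The instance is *satisfiable* if $G_m\ne0$. With $n\to\infty$, put

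$$
\alpha_-:=\sup\{\alpha:\operatorname{Prob}(G_{\lfloor\alpha n\rfloor}\ne0)\to1\},\qquad
\alpha_+:=\inf\{\alpha:\operatorname{Prob}(G_{\lfloor\alpha n\rfloor}\ne0)\to0\}.
$$

The standard model has $r=1$, and the growth of these numbers in $k$ has been an open problem since it was introduced. The classical $k$-SAT threshold is $2^k\log2-O(k)$ [AP]. In the quantum case Bravyi, Moore and Russell [BMR] proved $\alpha_+\le0.573\cdot2^k$ for $k\ge 4$. Ambainis, Kempe and Sattath [AKS] obtained $\alpha_-\ge2^k/(12\mathrm ek^2)$ from their quantum local lemma. A cavity computation of Sattath, Morampudi, Laumann and Moessner [SMLM] suggests the better lower constant $1/\mathrm e$. The best upper bound known to us is $\alpha_+=O(2^k/k)$, in a preprint of Ravelomanana [R].

Our main result settles the order. For fixed $r$ and $k\to\infty$,

$$
\Bigl(\frac1{\mathrm e}-o(1)\Bigr)\frac{2^k}{rk^2}\ \le\ \alpha_-\ \le\ \alpha_+\ \le\ \Bigl(\frac{\pi^2}4+o(1)\Bigr)\frac{2^k}{rk^2}.
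$$

Thus the local lemma is sharp up to a constant, and the quantum threshold is below the classical one by a factor of order $k^2$. We do not determine the constant or prove $\alpha_-=\alpha_+$, and we claim no improvement for small $k$.

The method has a parallel in Hiai and Petz [HP]. They bring two independent invariant projections to a block diagonal form. In that form the ranks are dictated by general position, and only one real variable remains, for which they prove a large deviation theorem. Our two projections are the next clause and the projection onto a subspace of the current solution space. The available symmetries are now products of one-qubit maps, so there is no exact block form. There is one in the closure of the orbit, however, and this suffices to bound ranks from below. The remaining real variable is a weight on the standard basis.

From [HP] we use the statement on ranks, but not the Jacobi density. Passing to leading monomials is a standard device of Gröbner theory [E, Chapter 15]. Bounding the rank of each new clause on the current solution space is also the approach of [R], where only the dimension of that space is followed.

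Section 1 contains the block form, and Section 2 derives an estimate valid for every weight. A suitable weight gives the upper bound in Section 3. The lower bound is proved in Section 4 by refining the argument of [AKS]. Section 5 gives further examples.

## 1. Block form of two projections

For $S\subset[n]$, let $|S\rangle$ be the standard basis vector of $\mathcal H$ having $1$ exactly at the qubits of $S$. For a function $a$ on $[n]$ we write $a(S):=\sum_{x\in S}a(x)$. A tuple is identified with the set of its entries when convenient.

We start with the part of [HP, Corollary 1.3(i)] that concerns ranks. By invariance, one of the two projections there may be held fixed.

**Lemma 1.1.** *Let $P$ be a unitarily invariant random projection of rank $r$ in $M_N(\mathbb C)$, and let $Q$ be a fixed projection of rank $l$. Then $\operatorname{rank}(PQ)=\min\{r,l\}$ almost surely.*

Fix $a:[n]\to\mathbb N$ such that the $2^n$ numbers $a(S)$ are distinct. The *leading set* of a nonzero $\psi\in\mathcal H$ is the set $S$ with the smallest $a(S)$ among those with $\langle S|\psi\rangle\ne0$. For a subspace $L$, let $\mathcal F(L)$ be the family of leading sets of its nonzero vectors. By Gaussian elimination, $L$ has a basis

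$$
\psi_S=|S\rangle+\sum_{a(S')>a(S)}c_{S,S'}|S'\rangle,\qquad S\in\mathcal F(L). \tag{1.1}
$$

In particular $|\mathcal F(L)|=\dim L$.

**Proposition 1.2.** *Fix $L$ and $T$. For $C\subset[n]\setminus T$, let $l_C$ be the number of $S\in\mathcal F(L)$ with $S\setminus T=C$. If $P$ is unitarily invariant of rank $r$, then almost surely*

$$
\dim(P_TL)\ \ge\ \nu:=\sum_C\min\{r,l_C\}.
$$

*Proof.* For an $r\times2^k$ matrix $M$, let $M_T$ denote $M$ acting on the qubits of $T$, tensored with the identity. We can realize $P$ as the projection onto $(\ker M)^\perp$, where $M$ has independent standard complex Gaussian entries. Then $\dim(P_TL)=\dim(M_TL)$. The inequality $\dim(M_TL)\ge\nu$ says that one of certain minors is nonzero, and these minors are polynomials in the entries of $M$. So it is enough to find one matrix satisfying it.

First consider the span $L^0$ of the vectors $|S\rangle$, $S\in\mathcal F(L)$. In the decomposition

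$$
\mathcal H=\bigoplus_{C\subset[n]\setminus T}\mathbb C^{2^k}\otimes|C\rangle,
$$

both $P_T$ and the projection onto $L^0$ are block diagonal. Their blocks at $C$ are $P$ and a fixed projection of rank $l_C$. Lemma 1.1, applied to the finitely many blocks, provides a matrix $M^0$ with $\dim(M^0_TL^0)=\nu$.

For $t>0$ put $g(t):=\bigotimes_x\operatorname{Diag}(1,t^{a(x)})$. By (1.1),

$$
t^{-a(S)}g(t)\psi_S\to|S\rangle\qquad(t\to0).
$$

Rank is lower semicontinuous, so $\dim(M_T^0\,g(t)L)\ge\nu$ for small $t$. Split $g(t)=g'\otimes g''$, with $g'$ acting on $T$. Then

$$
M_T^0\,g(t)=(I_r\otimes g'')\,(M^0g')_T .
$$

Since $g''$ is invertible, the matrix $M^0g'$ has the required property. ∎

## 2. Large deviation for the position relative to a flag

Fix a *weight* $w:[n]\to\{0,1,2,\dots\}$ and put $W:=w([n])$. Let $F_s$ be the projection onto the span of the $|S\rangle$ with $w(S)\ge s$. Thus

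$$
I=F_0\ge F_1\ge\dots\ge F_{W+1}=0.
$$

For a subspace $L$ we set $N_s(L):=\dim(L\cap\operatorname{ran}F_s)$.

A *test* for $w$ is a random family $\mathcal A$ of subsets of the random tuple $T$ in which no $r+1$ members have the same weight. It may use additional randomness. Numbers $h_0,\dots,h_W\in(0,1]$ are called *rates* for $w$ if some test satisfies

$$
\operatorname{Prob}(S\cap T\in\mathcal A)\ge h_{w(S)}\qquad\text{for every }S\subset[n]. \tag{2.1}
$$

**Lemma 2.1.** *Let $h_0,\dots,h_W$ be rates, $L$ a fixed subspace and $(T,P)$ a random clause. For $0\le s\le W$,*

$$
\mathbb E\,N_s(L\cap\ker P_T)\le(1-h_s)N_s(L)+h_sN_{s+1}(L).
$$

*Proof.* Define leading sets by means of $a(x):=2^nw(x)+2^{x-1}$. The numbers $a(S)$ are distinct, and $w(S)<w(S')$ implies $a(S)<a(S')$. Hence a nonzero vector lies in $\operatorname{ran}F_s$ exactly when its leading set has weight at least $s$.

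Put $L_s:=L\cap\operatorname{ran}F_s$, and let $\mathcal E$ consist of the members of $\mathcal F(L_s)$ of weight exactly $s$. Then $|\mathcal E|=N_s(L)-N_{s+1}(L)$.

Consider the sets $S\in\mathcal E$ with $S\cap T\in\mathcal A$. If $S\setminus T=C$, then $w(S\cap T)=s-w(C)$. So at most $r$ of these sets have the same $C$. Proposition 1.2, applied to $L_s$, gives almost surely

$$
\dim(P_TL_s)\ge\#\{S\in\mathcal E:S\cap T\in\mathcal A\}.
$$

By (2.1), the expectation of the right-hand side is at least $h_s|\mathcal E|$. Finally, $N_s(L\cap\ker P_T)=N_s(L)-\dim(P_TL_s)$. ∎

The recursion in the lemma is that of a walk which steps from $s$ to $s+1$ with probability $h_s$. The next theorem is an exponential tail bound for its passage time.

**Theorem 2.2.** *Let $h_0,\dots,h_W$ be rates, $h:=\min_sh_s$ and $0<\varepsilon<1$. For all $m$ and $0\le s\le W$,*

$$
\mathbb E\operatorname{rank}(G_m\wedge F_s)\le2^n\exp\Biggl(-\varepsilon h\Bigl(m-\frac1{1-\varepsilon}\sum_{j=s}^W\frac1{h_j}\Bigr)\Biggr).
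$$

*In particular, the right-hand side for $s=0$ is an upper bound for $\operatorname{Prob}(G_m\ne0)$.*

*Proof.* Put $\theta:=\varepsilon h$ and

$$
c_s:=\prod_{j=s}^W(1-\theta/h_j)^{-1},\qquad c_{W+1}:=1.
$$

Then $(1-h_s)c_s+h_sc_{s+1}=(1-\theta)c_s$. We claim that

$$
\mathbb E\operatorname{rank}(G_m\wedge F_s)\le2^nc_s(1-\theta)^m .
$$

This is clear for $m=0$ and for $s=W+1$. To pass from $m$ to $m+1$, condition on the first $m$ clauses and apply Lemma 2.1 to $L=\operatorname{ran}G_m$. The theorem follows from $1-\theta\le\mathrm e^{-\theta}$ and from $-\log(1-x)\le x/(1-\varepsilon)$ for $0\le x\le\varepsilon$. ∎

So the instance becomes unsatisfiable after about $\sum_s1/h_s$ clauses, provided this sum is much larger than $n/h$.

## 3. Unsatisfiable densities

For $j\ge2$ and $u\in\mathbb R$ define

$$
g_j(u):=\frac1{j+1}\sum_{i=0}^j(1+u)^i(1-u)^{j-i}
=\frac12\int_{-1}^1(1+ut)^j\,dt
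=\sum_{l\ge0}\binom j{2l}\frac{u^{2l}}{2l+1}. \tag{3.1}
$$

Suppose each of $j$ ordered points is selected independently with probability $(1+u)/2$. The selected points then form an initial segment, possibly empty, with probability $2^{-j}(j+1)g_j(u)$.

**Lemma 3.1.**

(a) *$g_j$ is even and nondecreasing on $[0,\infty)$, and $g_j(u)\ge1+j(j-1)u^2/6$.*

(b) *$g_j(u)\le\mathrm e^{j|u-v|}g_j(v)$ for all real $u,v$.*

(c) *$\displaystyle\lim_{j\to\infty}j\int_{\mathbb R}\frac{du}{g_j(u)}=\frac{\pi^2}2$.*

*Proof.* Part (a) is read off from the last expression in (3.1).

For (b) it suffices to show $g_j'\le jg_j$ on $[0,\infty)$. For $u\le1$, differentiate the integral and use $1+ut\ge\max\{t,0\}$. For $u\ge1$, note that $ug_j'\le jg_j$, because $g_j$ has nonnegative coefficients and degree at most $j$.

For (c), the integral formula shows that $g_j(y/j)\to\sinh y/y$, and (a) gives $g_j(y/j)\ge1+y^2/12$. By dominated convergence the limit is $\int_{\mathbb R}y\,dy/\sinh y=\pi^2/2$. ∎

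We now choose the weight. It is essentially a multiple of the Hamming weight, refined by two further digits in order to make $h$ large. Fix $r$, take $k$ large, and put

$$
b:=\lceil k^{2/3}\rceil,\qquad B:=b+1,\qquad K:=k-9b.
$$

Divide $[n]$ into classes $X_0,X_1,X_2,X_3$ of sizes

$$
n_1=n_2=n_3=\lfloor2bn/k\rfloor,\qquad n_0=n-3n_1.
$$

Let $w$ take the values $B^2,B,1,0$ on these classes, respectively. For $0\le s\le W$ set

$$
z_s:=\frac{2s-W}{B^2n_0}.
$$

**Proposition 3.2.** *There is an absolute constant $C_0$ such that, for all large $k$ and then all large $n$, the numbers*

$$
h_s:=\Bigl(1-\frac{C_0}b\Bigr)\,r\,2^{-k}(K+1)B^2\,g_K(z_s)
$$

*are rates for $w$.*

*Proof.* Call $T$ *regular* if it has between $b$ and $3b$ entries in each of $X_1,X_2,X_3$. If $T$ is not regular, put $\mathcal A:=\emptyset$.

A regular $T$ has at least $K$ entries in $X_0$. Let $T_0$ consist of the first $K$ of these. For $i=1,2,3$, let $T_i$ consist of the first $b$ entries in $X_i$. Let $T_4$ consist of the remaining $6b$ entries. Choose independently and uniformly a subset $A_4\subset T_4$ and a family $\mathcal B$ of $r$ distinct subsets of $T_3$. Let $\mathcal A$ be the family of all sets

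$$
A_0\cup A_1\cup A_2\cup A_3\cup A_4,
$$

where $A_i$ is an initial segment of $T_i$ for $i=0,1,2$, and $A_3\in\mathcal B$. Such a set has weight

$$
B^2|A_0|+B|A_1|+|A_2|+w(A_4).
$$

Since $|A_1|,|A_2|<B$, the weight determines $A_0,A_1,A_2$. Hence $\mathcal A$ is a test.

Fix $S$ of weight $s$, and write its density in $X_i$ as $(1+u_i)/2$. Regard $\mathcal A$ as a family of sets of positions in the tuple. We may then sample the entries of $T$ with replacement, at the cost of an additive error at most $k^2/n$ in (2.1).

By Chebyshev's inequality, $T$ is regular with probability $1-O(1/b)$. Condition on the classes of the entries of a regular tuple. The entries then belong to $S$ independently. Moreover, $S\cap T_3\in\mathcal B$ has probability $r2^{-b}$, and $S\cap T_4=A_4$ has probability $2^{-6b}$. The conditional probability of $S\cap T\in\mathcal A$ is therefore

$$
r\,2^{-k}(K+1)B^2\,g_K(u_0)\,g_b(u_1)\,g_b(u_2). \tag{3.2}
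$$

This is at least $2^{-k}$, so for large $n$ the sampling error is a relative error $O(1/b)$.

It remains to compare (3.2) with $g_K(z_s)$. We have

$$
z_s=u_0+\frac{n_1}{Bn_0}\Bigl(u_1+\frac{u_2}B\Bigr),\qquad
\frac{Kn_1}{Bn_0}\le\frac{2b\,(1-9b/k)}{B\,(1-6b/k)}\le2.
$$

Lemma 3.1(b) gives $g_K(z_s)\le g_K(u_0)\,\mathrm e^{2|u_1|+2/B}$. Since $|u_1|\le1$, Lemma 3.1(a) yields

$$
\mathrm e^{2|u_1|}\le1+7|u_1|
\le1+\frac{b(b-1)}6u_1^2+\frac{74}{b(b-1)}
\le\Bigl(1+\frac{74}{b(b-1)}\Bigr)g_b(u_1).
$$

Together with $g_b(u_2)\ge1$, this proves

$$
g_K(u_0)g_b(u_1)g_b(u_2)\ge(1-O(1/b))\,g_K(z_s),
$$

and (2.1) follows.

Finally, when $n_1\ge b$, every integer in $[0,W]$ is the weight of some set. Each $h_s$ is thus a lower bound for a probability, so $h_s\le1$. ∎

**Theorem 3.3.** *Fix $r\ge1$ and $\eta>0$. For all large $k$ and then all large $n$,*

$$
m\ge\Bigl(\frac{\pi^2}4+\eta\Bigr)\frac{2^k}{rk^2}\,n
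\quad\text{implies}\quad
\operatorname{Prob}(G_m\ne0)\le\mathrm e^{-n}.
$$

*Proof.* Put $\sigma:=2^k/(rk^2)$ and use the rates of Proposition 3.2. The points $z_s$ have spacing $2/(B^2n_0)$. The function $1/g_K$ is at most $1$ and is monotone on each half-line. Hence

$$
\sum_{s=0}^W\frac1{g_K(z_s)}\le2+\frac{B^2n_0}2\int_{\mathbb R}\frac{du}{g_K(u)}.
$$

Now $K/k\to1$, $n_0\le n$ and $B^2\ge k^{4/3}$. By Lemma 3.1, for large $k$ and then large $n$,

$$
\sum_{s=0}^W\frac1{h_s}\le\Bigl(\frac{\pi^2}4+\frac\eta4\Bigr)\sigma n,
\qquad h\ge\frac{k^{1/3}}{2\sigma}.
$$

Choose $\varepsilon>0$, depending only on $\eta$, such that

$$
\frac{\pi^2/4+\eta/4}{1-\varepsilon}\le\frac{\pi^2}4+\frac\eta2.
$$

Theorem 2.2 gives

$$
\operatorname{Prob}(G_m\ne0)\le2^n\exp\bigl(-\varepsilon\eta k^{1/3}n/4\bigr),
$$

which is at most $\mathrm e^{-n}$ for large $k$. ∎

## 4. Satisfiable densities

The next lemma is a form of the quantum local lemma of [AKS] and [SMLM]. We include its short proof. The *relative* dimension of a subspace, or rank of a projection, is its dimension divided by that of the whole space.

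**Lemma 4.1.** *Let $k\ge2$. Consider finitely many projections $P_c$, where $P_c$ has relative rank $\rho_c$ and acts on a nonempty set $T_c$ of at most $k$ qubits. Suppose that*

$$
\sum_{c:\,x\in T_c}\rho_c\le\frac1{\mathrm ek}\qquad\text{for every qubit }x.
$$

*Then their common kernel has relative dimension at least $\prod_c(1-4\rho_c)$.*

*Proof.* For a subfamily $U$, let $R(U)$ be the relative dimension of its common kernel. Let $U^Y$ consist of the members of $U$ that avoid the set of qubits $Y$. The common kernel of $U$ lies in that of $U^{T_c}$, and the latter is defined on qubits that $P_c$ does not touch. Therefore

$$
R(U)-R(U\cup\{c\})\le\rho_c\,R(U^{T_c}). \tag{4.1}
$$

We show by induction on $|U|$ that

$$
R(U)\ge(1-1/k)\,R(U^{\{x\}})\qquad\text{for every }x. \tag{4.2}
$$

Put $V:=U^{\{x\}}$; we may assume $V\ne U$. For $c\in U\setminus V$, apply the induction hypothesis successively at the other qubits of $T_c$. This gives

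$$
R(V^{T_c})\le(1-1/k)^{-(k-1)}R(V)\le\mathrm eR(V).
$$

Codimension inside the common kernel of $V$ is subadditive. So by (4.1),

$$
R(V)-R(U)\le\sum_{c\in U\setminus V}\mathrm e\rho_cR(V)\le R(V)/k,
$$

which is (4.2).

Now (4.2) implies $R(U^{T_c})\le(1-1/k)^{-k}R(U)\le4R(U)$. Hence $R(U\cup\{c\})\ge(1-4\rho_c)R(U)$ by (4.1), and we add the projections one at a time. ∎

A random instance has qubits of large degree, so the lemma cannot be applied to it directly. As in [AKS], we first separate a small exceptional set.

**Theorem 4.2.** *Fix $r\ge1$ and $0<\eta<1/\mathrm e$, and let $k$ be large. If*

$$
m\le\Bigl(\frac1{\mathrm e}-\eta\Bigr)\frac{2^k}{rk^2}\,n,
$$

*then, with probability tending to $1$ as $n\to\infty$, the random tuples have the following property. For every choice of projections of rank at most $r$ on them,*

$$
\operatorname{rank}G_m\ge2^n\mathrm e^{-13n/k^2}.
$$

*Proof.* Put $\kappa:=2^{-5k}$ and $D:=2^k/(\mathrm erk)-3$. Let $Y_0$ be the set of qubits lying in more than $D$ clauses. We first show that the following hold with probability tending to $1$:

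(i) $|Y_0|\le2^{-6k}n$.

(ii) Any $j$ clauses, $1\le j\le\kappa n$, cover more than $(k-5/4)j$ qubits.

The degree of a qubit is binomial with mean at most $(1-\mathrm e\eta)2^k/(\mathrm erk)$. By Chernoff's bound, it exceeds $D$ with probability at most $2^{-7k}$ for large $k$. Changing one tuple changes $|Y_0|$ by at most $2k$, so the bounded differences inequality gives (i).

If (ii) fails for $j$ given clauses, then at least $q:=\lceil5j/4\rceil$ of their $kj$ entries repeat an earlier entry. Each entry does so with conditional probability at most $2kj/n$. The probability that (ii) fails for a given $j$ is thus at most

$$
\binom mj\binom{kj}q\Bigl(\frac{2kj}n\Bigr)^q
\le\Bigl(\frac{\mathrm e2^kn}j\Bigr)^j\Bigl(\frac{2\mathrm ek^2j}n\Bigr)^{5j/4}
\le\Bigl(\frac12\Bigl(\frac j{\kappa n}\Bigr)^{1/4}\Bigr)^j
$$

for large $k$. The sum over $j\le\kappa n$ tends to $0$. From now on assume (i) and (ii).

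*The exceptional set.* Start with $Y=Y_0$ and apply the following rules as long as possible.

- If a clause is not contained in $Y$ but has at least two qubits in $Y$, add its qubits to $Y$.
- If a qubit outside $Y$ lies in two clauses that both meet $Y$, add the qubits of these two clauses to $Y$.

The first rule uses one new clause and adds at most $k-2$ qubits. The second uses two new clauses and adds at most $2k-3$ qubits. After $j$ clauses have been used, $Y$ contains them all and

$$
|Y|\le|Y_0|+(k-3/2)j.
$$

As long as $j\le\kappa n$, property (ii) forces $j\le4|Y_0|$. Since $j$ increases by at most $2$ at each step and $4|Y_0|+2\le\kappa n$, the process stops with

$$
|Y|\le4k|Y_0|<\kappa n/2.
$$

At that point, every clause not contained in $Y$ has at most one qubit in $Y$. Moreover, each qubit outside $Y$ lies in at most $D$ clauses, at most one of which meets $Y$.

*Clauses contained in $Y$.* By (ii), there are fewer than $\kappa n$ of these. Any $j\ge1$ of them cover more than $(k-5/4)j$ qubits, so more than $(k-5/2)j$ qubits are covered exactly once. Hence one of the $j$ clauses has at least $k-2$ qubits belonging to none of the others.

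Removing such clauses successively and reversing the order, we list the clauses in $Y$ so that each has at most two qubits in common with the union of its predecessors. For each clause in turn, choose a nonzero vector on its new qubits that satisfies it whatever the state of its old qubits. This imposes at most $4r$ linear conditions in dimension at least $2^{k-2}$, so it is possible. Tensoring these vectors, with arbitrary nonzero vectors on the unused qubits of $Y$, gives $\psi_Y\ne0$ annihilated by all clauses in $Y$.

*The other clauses.* Suppose a clause $P$ has exactly one qubit $y$ in $Y$. Replace it by the projection $P'$ onto the span of the vectors $\langle i|_y\,v$, where $i\in\{0,1\}$ and $v\in\operatorname{ran}P$. Then $P\le I_y\otimes P'$, and $P'$ has relative rank at most $4r2^{-k}$.

We obtain an instance on $[n]\setminus Y$ in which the relative ranks at each qubit sum to at most

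$$
(D+3)r2^{-k}=\frac1{\mathrm ek}.
$$

Each of its solutions, tensored with $\psi_Y$, solves the original instance. By Lemma 4.1,

$$
\operatorname{rank}G_m\ge2^{n-|Y|}(1-16r2^{-k})^m
\ge2^n\exp\bigl(-|Y|-32r2^{-k}m\bigr)
\ge2^n\mathrm e^{-13n/k^2}.\qquad\blacksquare
$$

Theorems 3.3 and 4.2 prove the bounds stated in the introduction. They also show that a constant factor in the density takes the entropy per qubit from $\log2-O(k^{-2})$ to unsatisfiability.

## 5. Further applications

Theorem 2.2 applies to any weight, and Proposition 1.2 needs less than full unitary invariance. We illustrate both points for $r=1$.

**Example 5.1.** Take $w=0$, and let $\mathcal A$ consist of one uniformly random subset of $T$. Then $h_0=2^{-k}$, and letting $\varepsilon\to1$ gives the first moment bound $\alpha_+\le2^k\log2$.

Next take $w=1$, and let $\mathcal A$ consist of the $k+1$ initial segments of $T$. Up to a factor tending to $1$ as $n\to\infty$, we obtain the rates

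$$
h_s=2^{-k}(k+1)\,g_k(2s/n-1).
$$

The sum $\sum_s1/h_s$ already has order $2^kn/k^2$. One factor $k$ comes from the $k+1$ segments. The other appears because only about $n/k$ levels near $n/2$ are slow to cross. However, $n/h$ has the larger order $2^kn/k$, and $\varepsilon=1-k^{-1/2}$ yields only

$$
\alpha_+\le(\log2+o(1))\,2^k/k.
$$

The two extra digits in Section 3 multiply $h$ by about $k^{4/3}$ while leaving the sum asymptotically unchanged.

**Example 5.2.** Let each clause project onto a product vector $v_1\otimes\dots\otimes v_k$, where the $v_i$ are independent uniform unit vectors in $\mathbb C^2$.

In the proof of Proposition 1.2 we can take $M^0=(1,1)^{\otimes k}$, which has rank one on every nonzero block of $L^0$. The matrix $M^0g'$ is again a tensor product of $k$ rows. Hence the relevant minor is a nonzero polynomial in the entries of these rows, and the proposition remains valid. So do Theorems 2.2 and 3.3, while Theorem 4.2 holds for arbitrary projections.

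The threshold of this model therefore also has order $2^k/k^2$. If the $v_i$ are instead drawn uniformly from the two standard basis vectors, the model is classical random $k$-SAT, whose threshold is asymptotic to $2^k\log2$. Thus the loss of the factor $k^2$ does not require entangled clauses.

## References

[AP] D. Achlioptas and Y. Peres, The threshold for random $k$-SAT is $2^k\log2-O(k)$, *J. Amer. Math. Soc.* **17** (2004), 947–973.

[AKS] A. Ambainis, J. Kempe and O. Sattath, A quantum Lovász local lemma, *J. ACM* **59** (2012), Article 24.

[B] S. Bravyi, Efficient algorithm for a quantum analogue of 2-SAT, *Contemp. Math.* **536** (2011), 33–48.

[BMR] S. Bravyi, C. Moore and A. Russell, Bounds on the quantum satisfiability threshold, in *Innovations in Computer Science*, 2010.

[E] D. Eisenbud, *Commutative Algebra with a View Toward Algebraic Geometry*, Springer, 1995.

[HP] F. Hiai and D. Petz, Large deviations for functions of two random projection matrices, arXiv preprint, 2005.

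[LMSS] C. R. Laumann, R. Moessner, A. Scardicchio and S. L. Sondhi, Random quantum satisfiability, *Quantum Inf. Comput.* **10** (2010), 1–15.

[R] J. B. Ravelomanana, A slice-rank drift bound for random quantum $k$-SAT, preprint, 2026. (Cited from memory; no proof above depends on it.)

[SMLM] O. Sattath, S. C. Morampudi, C. R. Laumann and R. Moessner, When a local Hamiltonian must be frustration-free, *Proc. Natl. Acad. Sci. USA* **113** (2016), 6433–6437; arXiv:1509.07766.
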